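\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\Link}{\mathsf{Link}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\inst}{\mathcal{I}}

\title{Dynamic Diameter in Planar Metrics with Subpolynomial Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic diameter data structure stores an edge-weighted graph under insertions and deletions of edges, and reports the largest distance after each update. In planar graphs, exact answers require $n^{1-o(1)}$ time per update under the Strong Exponential Time Hypothesis, as shown by Abboud, Mozes, and Weimann. For $(1+\eps)$-approximate answers, no sublinear update time appears to have been known.

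We give a deterministic data structure that maintains $(1+\eps)$-approximations of the diameter, the radius, and all eccentricities of a fully dynamic planar graph. For fixed $\eps$ and polynomially bounded weights, its amortized update time is $2^{\Oh(\sqrt{\log n\log\log n})}$. The update time remains $n^{o(1)}$ whenever $1/\eps=n^{o(1)}$.

The proof turns any bound on the size of static furthest neighbor coresets in a minor-closed class into a dynamic data structure. We apply it to the polynomial coresets of Kluk, Le, Nadara, Pilipczuk, Tierno, and Vinayak. The same reduction has two further consequences.
\begin{enumerate}
\item For fixed $k$, a $(1+\eps)$-approximate $k$-center solution can be maintained within the same time, in planar graphs and in graphs of bounded genus.
\item For fixed $k$ and $\eps$, all these problems admit update time $n^{o(1)}$ in every proper minor-closed class.
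\end{enumerate}
\end{abstract}

\section{Introduction}

\paragraph{Diameter and furthest neighbor.}
Let $G$ be an undirected edge-weighted graph and let $P\subseteq V(G)$ be a set of points. A \emph{furthest neighbor} of a vertex $v$ is a point of $P$ at maximum distance from $v$, and this distance is the \emph{eccentricity} of $v$. The \emph{diameter} of $P$ is the largest eccentricity of a point of $P$, and the \emph{radius} is the smallest eccentricity of a vertex. For $P=V(G)$ these are the usual graph parameters.

In static planar graphs, the diameter can be computed exactly in time $\widetilde{\Oh}(n^{3/2})$~\cite{ZP26}. Weimann and Yuster~\cite{WY16} gave a near-linear $(1+\eps)$-approximation. Later work~\cite{CS19,LP19,CKT22} made the dependence on $1/\eps$ polynomial and reduced the time to $\Oh(n\log n)$ for fixed $\eps$. A near-linear approximation for planar digraphs was found very recently~\cite{AKMR26}.

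\paragraph{Dynamic planar graphs.}
Suppose now that edges are inserted and deleted, and that $G$ stays planar. For approximating the distance between two \emph{given} vertices, the time per operation went down from $\widetilde{\Oh}(n^{2/3})$~\cite{KS98} to $\widetilde{\Oh}(\sqrt n)$~\cite{ACG12}, and then to $n^{o(1)}$ in the work of Filtser, Goranci, Patel, and Probst Gutenberg~\cite{FGPP24}. See also~\cite{FGMPP26} for minimum cuts. A distance oracle, however, does not tell us which two vertices are far apart.

Abboud, Mozes, and Weimann~\cite{AMW23} studied the diameter of dynamic planar graphs. They proved that, under the Strong Exponential Time Hypothesis (SETH), maintaining it exactly takes $n^{1-o(1)}$ amortized time per update. In general graphs, good approximations are conditionally hard to maintain as well~\cite{AHRVW19}, although an $n^{o(1)}$-approximation is available with subpolynomial update time~\cite{KMP24}. This leaves open the $(1+\eps)$-approximate problem in planar graphs. We know of no earlier sublinear bound for it, for either the diameter or the radius. We show that subpolynomial time suffices.

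Throughout, weights are integers from $\{1,\dots,W\}$. \emph{Amortized update time} $u$ means that the preprocessing and any $t$ updates together take time $\Oh((n+t)u)$.

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$ and let $1\le L\le\log_2 n$ be an integer. Let $G$ be an $n$-vertex graph that undergoes edge insertions and deletions and is planar at all times. Let $P\subseteq V(G)$ undergo insertions and deletions of points. There is a deterministic data structure with amortized update time
\[ n^{\Oh(1/L)}\cdot\big(\eps^{-1}\log(nW)\big)^{\Oh(L)} \]
that
\begin{enumerate}
\item maintains $(1+\eps)$-approximations of the diameter and the radius of $P$, with a witnessing pair and a witnessing center; and
\item given any vertex, returns a $(1+\eps)$-approximate furthest neighbor and a $(1+\eps)$-approximation of its eccentricity in worst-case time $\Oh(L)$.
\end{enumerate}
\end{theorem}

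For fixed $\eps$ and $W=\poly(n)$, the choice $L=\lceil\sqrt{\log n/\log\log n}\,\rceil$ gives update time $2^{\Oh(\sqrt{\log n\log\log n})}$. A constant $L$ gives constant query time and update time $\Oh(n^\gamma)$, for any desired $\gamma>0$. The updates need not respect an embedding. As the data structure is deterministic, they may also depend on its earlier answers.

\paragraph{Coresets.}
Fix a constant $k\ge1$; Theorem~\ref{thm:main} needs only $k=1$. A \emph{center set} is a nonempty set of at most $k$ vertices. Write $\cost_G(P,Z)=\max_{p\in P}\dist_G(p,Z)$.

\begin{definition}[Coreset]
A set $Q\subseteq P$, nonempty if $P$ is nonempty, is an \emph{$\eta$-coreset} for $P$ in $G$ if $\cost_G(P,Z)\le(1+\eta)\,\cost_G(Q,Z)$ for every center set $Z\subseteq V(G)$. A graph class $\cG$ has \emph{coreset function} $f\ge1$ if, for all $\eta\in(0,1/2]$, every point set in every connected weighted graph from $\cG$ has an $\eta$-coreset of size at most $f(\eta)$.
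\end{definition}

Bourneuf and Pilipczuk~\cite{BP25} proved that every proper minor-closed class has a coreset function $2^{\poly(1/\eta)}$. Kluk, Le, Nadara, Pilipczuk, Tierno, and Vinayak~\cite{KLN26} bounded the comatching index of planar metrics and deduced that planar graphs have a \emph{polynomial} coreset function. Thus a few points account for all eccentricities, and it is natural to try to maintain these points. There are two obstacles.

\begin{itemize}
\item \textbf{Obstacle (i).} A coreset is valid for one metric. A single update can make a discarded point the only acceptable answer, and this point may lie far from the updated edge.
\item \textbf{Obstacle (ii).} A coreset depends on all possible queries. Hence it cannot be computed in a small graph that preserves only the distances among the points that are still kept.
\end{itemize}

\subsection{Our main results}

To handle Obstacle (ii), we compress the points and the queries together. An \emph{instance} is a triple $\inst=(G,P,C)$ with $P,C\subseteq V(G)$, where $C$ is the set of possible queries. An \emph{update} inserts an isolated vertex, inserts or deletes an edge, or changes the membership of one vertex in $P$ or $C$. For $x,y\in[0,\infty]$, write $x\approx_\alpha y$ if $x\le\alpha y$ and $y\le\alpha x$.

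\begin{definition}[Sketch]
An \emph{$\alpha$-sketch} of $(G,P,C)$ is an instance $(G',P',C')$ with $V(G')\subseteq V(G)$, $P'\subseteq P$, and $C'\subseteq C$, together with a map $\tau\colon C\to C'$ that is the identity on $C'$, such that:
\begin{itemize}
\item[(S1)] $\dist_G(c,q)\approx_\alpha\dist_{G'}(\tau(c),q)$ for all $c\in C$ and $q\in P'$;
\item[(S2)] $\cost_G(P,Z)\le\alpha\cdot\cost_G(P',Z)$ for every center set $Z\subseteq C$.
\end{itemize}
\end{definition}

Fix a proper minor-closed class $\cG$ with coreset function $f$. Hidden constants depend only on $\cG$ and $k$. For $D\ge2$, call a weighted graph \emph{$D$-bounded} if it belongs to $\cG$, has at most $D$ vertices, and has no simple path of length more than $D$. Our main technical result handles Obstacle (i). It maintains a sketch that is much smaller than its input and changes only slightly more often.

\begin{theorem}[Dynamic Sketch]\label{thm:sketch}
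For all $\eta\in(0,1/2]$ and $D\ge2$ there is a positive integer $\kappa=(f(\eta)\,\eta^{-1}\log D)^{\Oh(1)}$ such that the following holds for all positive integers $m$ and $\rho$. Suppose that an instance initially has at most $m\rho$ vertices and undergoes at most $m$ updates, and that its graph is always $D$-bounded. Then a $(1+\eta)^3$-sketch, with $\tau$ stored explicitly, can be maintained deterministically in total time $m(\rho\kappa)^{\Oh(1)}$. The sketch has at most $\kappa m$ vertices and undergoes at most $\kappa m$ updates in total. Its graph is $D$-bounded initially and after each of these updates.
\end{theorem}

It is essential that $\kappa$ does not depend on $\rho$. Stacking $L$ sketches gives the general reduction.

\begin{theorem}[Static Coresets to Dynamic Coresets]\label{thm:general}
Let $\eps\in(0,1)$, let $L\ge1$ be an integer, and put $\eta=\eps/(180L)$. Let $G$ be an $n$-vertex graph that stays in $\cG$ under edge insertions and deletions, and let $P\subseteq V(G)$ undergo insertions and deletions. There is a deterministic data structure with amortized update time
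\[ n^{\Oh(1/L)}\cdot\big(f(\eta)\,\eta^{-1}\log(nW)\big)^{\Oh(L)} \]
that provides both items of Theorem~\ref{thm:main}. It also maintains an $\eps$-coreset for $P$ in $G$ of size $\Oh(f(\eps/20)^2)$, and a center set whose cost is within a factor $1+\eps$ of the minimum.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} to planar graphs with $k=1$. By~\cite{KLN26} we may take $f(\eta)=\eta^{-\Oh(1)}$, and $L\le\log_2n$ gives $1/\eta=\Oh(\eps^{-1}\log n)$.
\end{proof}

\begin{table}[ht]
\centering
\small
\begin{tabular}{llll}
\toprule
\textbf{Problem} & \textbf{Graph class} & \textbf{Time per update} & \textbf{Reference}\\
\midrule
Exact diameter & Planar & $\widetilde{\Oh}(n^{3/2})$, by recomputation & \cite{ZP26}\\
 & Planar & at least $n^{1-o(1)}$, under SETH & \cite{AMW23}\\
\midrule
$(1+\eps)$-diameter & Planar & $\Oh(n\log n)$, by recomputation & \cite{CKT22}\\
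\midrule
$(1+\eps)$-diameter, radius, & Planar & $2^{\Oh(\sqrt{\log n\log\log n})}$ & Thm.~\ref{thm:main}, Cor.~\ref{cor:genus}\\
eccentricities, $k$-center & Bounded genus & $2^{\Oh(\sqrt{\log n\log\log n})}$ & Cor.~\ref{cor:genus}\\
 & Minor-free & $n^{o(1)}$ & Cor.~\ref{cor:minor}\\
\bottomrule
\end{tabular}
\caption{Fully dynamic bounds for fixed $\eps$ and $k$, and polynomially bounded weights.}
\end{table}

\subsection{Other results}

\paragraph{Bounded genus and $k$-center.}
The polynomial coresets of~\cite{KLN26} exist for every fixed $k$ and every fixed genus. Theorem~\ref{thm:general} therefore gives the following.

\begin{corollary}\label{cor:genus}
For fixed $g$ and $k$, Theorem~\ref{thm:main} holds for graphs of Euler genus at most $g$. Within the same time one can maintain a $(1+\eps)$-approximate $k$-center solution for $P$ and an $\eps$-coreset of size $\poly(1/\eps)$.
\end{corollary}

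For comparison, the fully dynamic $k$-center algorithm of Cruciani et al.~\cite{CFGNS24} works in general graphs and for all $k$, with ratio $2+\eps$ and polynomial update time.

\paragraph{Minor-free graphs.}
By~\cite{BP25}, we can always take $f(\eta)=2^{\eta^{-c}}$ for a constant $c\ge1$. For fixed $\eps$ and $W=\poly(n)$, the choice $L=\lceil(\log n)^{1/(c+2)}\rceil$ gives update time $2^{\Oh((\log n)^{1-1/(c+2)})}$.

\begin{corollary}\label{cor:minor}
For every proper minor-closed class, fixed $\eps$ and $k$, and $W=\poly(n)$, the data structure of Theorem~\ref{thm:general} can be run with amortized update time $n^{o(1)}$ and query time $o(\log n)$.
\end{corollary}

\paragraph{The range of $\eps$.}
Let $W=\poly(n)$. Choosing $L=\lceil\sqrt{\log n/\log(\eps^{-1}\log n)}\,\rceil$ in Theorem~\ref{thm:main} gives update time $n^{o(1)}$ whenever $1/\eps=n^{o(1)}$. This needs the polynomial bound of~\cite{KLN26}: with exponential coresets, our reduction is already useless at $\eps=1/\log n$.

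Under SETH, the range cannot be extended to $\eps=n^{-\gamma}$ for a constant $\gamma>0$. The lower bound of~\cite{AMW23} allows polynomial preprocessing and uses polynomially bounded integer weights. So on its $N$-vertex instances a $(1+N^{-c})$-approximation determines the exact diameter, for some constant $c$. It remains to pad these instances with isolated vertices outside $P$ until $n^\gamma\ge N^{c}$.

Our update times are amortized. We do not know whether they can be made worst-case or polylogarithmic.

\subsection{Organization of the paper}

Section~\ref{sec:over} outlines the proof of Theorem~\ref{thm:sketch}, and Section~\ref{sec:prelim} states the results we use. Section~\ref{sec:stack} derives Theorem~\ref{thm:general} from Theorem~\ref{thm:sketch}, which is proved in Section~\ref{sec:sketch}.

\section{Overview of the Proof of Theorem~\ref{thm:sketch}}\label{sec:over}

We cut the initial graph into pieces with $\Oh(\rho^3)$ vertices. An update concerns at most two pieces, so we can afford any polynomial-time computation inside them. The difficulty is to keep the number of \emph{changes} to the sketch independent of $\rho$. The boundary vertices and the vertices involved in updates are called terminals.

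\paragraph{Phase one: shortcuts.}
In each piece we fix a family of paths, called shortcuts, such that every distance is approximated by a walk of few shortcuts. We obtain them by iterating the distance approximating minors of Chang and Conroy~\cite{CC25}, in the manner of the bootstrapping in~\cite{CKT22,CC25}. The same shortcuts remain sufficient after deletions, provided that a walk may stop at terminals. The proof takes steps proportional to the distance from the deleted edges, as in forbidden-set labeling~\cite{ACGP10}.

The graph formed by the shortcuts need not be minor-free, but its shallow minors are sparse. We prove this by a sampling argument similar to the one of Wood~\cite{Wood25} for gap-planar graphs.

\paragraph{Phase two: active vertices.}
We extend the terminals to a slowly growing set of active vertices. Short walks from an inactive vertex, stopped at the first active vertex, will reach only a few active vertices. This is an online form of the closure lemma of Drange et al.~\cite{Drange16}. We also order the active vertices. The order lets us split the inactive points into groups such that an activation disturbs only a few groups.

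\paragraph{Phase three: local coresets.}
Each group has a territory, which is a subgraph without deleted edges, and a few active vertices called gates. An approximately shortest path from a point of the group either stays in the territory or runs inside it to a gate. Following~\cite{LP19,KLN26}, we split the group by rounded distance profiles to the gates, and use VC-dimension to count the classes.

Points of one class are interchangeable for paths through a gate. For paths that stay in the territory, we keep a coreset of the class, computed in the metric of the territory. This metric does not change until the group is disturbed, so the static coreset theorem applies.

We run the selection once for $P$ and once for $C$, and then sparsify the graph while preserving the distances among the selected vertices. Dynamic distance sparsifiers for planar graphs are due to~\cite{FGPP24}. We derive the version we need from the first two phases.

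\section{Preliminaries}\label{sec:prelim}

Graphs are simple unless called multigraphs. Distances between components are infinite, and $\cost_G(\emptyset,Z)=0$. Fix $h\ge2$ such that the graphs in $\cG$ are $K_h$-minor-free. We use the standard fact that graphs excluding a fixed minor have linearly many edges. We work on a word RAM with words of $\Omega(\log(nW))$ bits.

\subsection{VC-dimension and coresets}

By the Sauer--Shelah lemma, a set system of VC-dimension $d$ on $N$ elements has $\Oh(N^d)$ sets.

\begin{theorem}[{\cite{CEV07,LW24}; see~\cite[Section~3.1]{KLN26}}]\label{thm:vc}
Let $H$ be a weighted $K_h$-minor-free graph. The balls of $H$ form a set system of VC-dimension at most $h-1$. For every $\Gamma\subseteq V(H)$, the same bound holds for the sets $\{(a,x)\in\Gamma\times\mathbb{R}:\dist_H(v,a)\le x\}$, where $v$ ranges over $V(H)$.
\end{theorem}

\begin{theorem}[\cite{KLN26,BP25}]
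For fixed $k$ and $g$, the graphs of Euler genus at most $g$ have a coreset function $\eta^{-\Oh(1)}$~\cite{KLN26}. For fixed $k$, every proper minor-closed class has a coreset function $2^{\eta^{-\Oh(1)}}$~\cite{BP25}.
\end{theorem}

We need only the existence of these coresets, because of the next lemma.

\begin{lemma}\label{lem:static}
Given a possibly disconnected weighted graph $H\in\cG$ and $Y\subseteq V(H)$, an $\eta$-coreset for $Y$ in $H$ of size $\Oh(f(\eta)^2)$ can be computed deterministically in polynomial time.
\end{lemma}
\begin{proof}
Assume $Y\ne\emptyset$. If $Y$ meets more than $k$ components, then $k+1$ points from different components form a coreset. Otherwise, the union of coresets for the individual components is a coreset. So there is one of size at most $(k+1)f(\eta)$.

The coresets are exactly the hitting sets of the sets $\{p\in Y:(1+\eta)\dist_H(p,Z)\ge\cost_H(Y,Z)\}$, over all center sets $Z$. There are polynomially many such sets. Each is the complement in $Y$ of a union of at most $k$ balls, so by Theorem~\ref{thm:vc} they have VC-dimension $\Oh(1)$. In such a system, the deterministic algorithm of Br\"onnimann and Goodrich~\cite{BG95} finds a hitting set of size $\Oh(s\log(2s))$, where $s$ is the optimum.
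\end{proof}

\subsection{Divisions and distance approximating subgraphs}

A \emph{division} of a graph is a family of subgraphs, called \emph{pieces}, that partition its edges and cover its vertices. A vertex in two or more pieces is a \emph{boundary vertex}, and $\partial H$ denotes the set of boundary vertices of a piece $H$. Frederickson's recursion~\cite{Fre87}, applied with the linear-time separators of size $\Oh(N^{2/3})$ of Reed and Wood~\cite{RW09}, gives the following.

\begin{theorem}\label{thm:division}
Given an $N$-vertex $K_h$-minor-free graph and an integer $\rho\ge1$, one can compute deterministically in time $\Oh(N\log N)$ a division into $\Oh(N/\rho+1)$ pieces, each with $\Oh(\rho^3)$ vertices, such that $\sum_H|\partial H|=\Oh(N/\rho)$. We call it a \emph{$\rho$-division}.
\end{theorem}

\begin{theorem}[Chang and Conroy~\cite{CC25}]\label{thm:dam}
Given a $D$-bounded graph $H$, a set $S\subseteq V(H)$, and $\gamma\in(0,1)$, one can compute deterministically in polynomial time a subgraph $H'$ containing $S$ such that $\dist_{H'}(a,b)\le(1+\gamma)\dist_H(a,b)$ for all $a,b\in S$, and all but $|S|\cdot(\gamma^{-1}\log D)^{\Oh(1)}$ vertices of $H'$ have degree two.
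\end{theorem}

Theorem~1.1 of~\cite{CC25} is phrased in terms of a minor. That minor is built by taking a union of paths of $H$ and suppressing the degree-two vertices outside $S$; see~\cite[Section~1.2]{CC25}. The graph $H'$ above is this union, taken in each component of $H$.

\section{From Sketch to Data Structure: Proof of Theorem~\ref{thm:general}}\label{sec:stack}

\subsection{Composing sketches}

\begin{lemma}\label{lem:compose}
If $\inst'$ is an $\alpha$-sketch of $\inst$ with map $\tau$, and $\inst''$ is a $\beta$-sketch of $\inst'$ with map $\tau'$, then $\inst''$ is an $\alpha^3\beta$-sketch of $\inst$ with map $\tau'\circ\tau$.
\end{lemma}
\begin{proof}
The composed map is the identity on $C''$, and (S1) holds with factor $\alpha\beta$ because $P''\subseteq P'$. For a center set $Z\subseteq C$, applying (S2), (S1), (S2), and (S1) in turn gives
\begin{align*}
\cost_G(P,Z)&\le\alpha\,\cost_G(P',Z)\le\alpha^2\,\cost_{G'}(P',\tau(Z))\\
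&\le\alpha^2\beta\,\cost_{G'}(P'',\tau(Z))\le\alpha^3\beta\,\cost_G(P'',Z).\qedhere
\end{align*}
\end{proof}

\subsection{The proof}

Assume $n\ge2$. Let $D=nW$, let $\kappa$ be given by Theorem~\ref{thm:sketch}, and put
\[ \rho=\lceil n^{1/L}\rceil,\qquad m_i=\kappa^i\rho^{L-1-i}\quad(0\le i<L). \]

\paragraph{The levels.}
Let $\inst_0=(G,P,V(G))$. For $0\le i<L$, level $i$ runs Theorem~\ref{thm:sketch} on $\inst_i$ with parameters $m_i$ and $\rho$, and its sketch is $\inst_{i+1}$. The updates of $\inst_{i+1}$ are passed one at a time to level $i+1$. Once level $i$ has received $m_i$ updates, we restart it on its current instance, and restart all later levels on the resulting new sketches. A \emph{run} of a level lasts from one start to the next.

The instance $\inst_0$ has at most $\rho m_0$ vertices, and $\kappa m_i=\rho m_{i+1}$ for $i<L-1$. By induction, every level satisfies the assumptions of Theorem~\ref{thm:sketch}, and $\inst_L=(G_L,P_L,C_L)$ has at most $\kappa^L$ vertices.

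For $i<L-1$, a run of level $i$ produces at most $\rho m_{i+1}$ updates, so it contains at most $\rho+1\le2\rho$ runs of level $i+1$. The time spent on all levels during one run of level $0$ is therefore at most
\[ \sum_{i<L}(2\rho)^i\,m_i\,(\rho\kappa)^{\Oh(1)}\le m_0\cdot L(2\kappa)^L(\rho\kappa)^{\Oh(1)}. \]
During $t$ updates, level $0$ has at most $1+t/m_0$ runs. Since $\rho\le2n^{1/L}$ and $m_0\le2^Ln$, the total time is as claimed. We can also afford any polynomial-time computation on $\inst_L$ after each update of $\inst_0$.

\paragraph{The answers.}
After each update, use Lemma~\ref{lem:static} to compute an $(\eps/20)$-coreset $Q$ for $P_L$ in $G_L$. Then $(G_L,Q,C_L)$, with the identity map, is a $(1+\eps/20)$-sketch of $\inst_L$. Put $\beta=1+\eps/8$, so that
\[ (1+\eta)^{9L}(1+\eps/20)\le e^{\eps/10}\le\beta\qquad\text{and}\qquad\beta^4\le1+\eps. \]
Applying Lemma~\ref{lem:compose} from the last level to the first shows that $(G_L,Q,C_L)$ is a $\beta$-sketch of $\inst_0$. Its map $\tau\colon V(G)\to C_L$ is evaluated by following $L$ pointers. By (S2), $Q$ is an $\eps$-coreset for $P$ in $G$.

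For a center set $Z\subseteq V(G)$, let $E(Z)=\beta^{-1}\cost_{G_L}(Q,\tau(Z))$. Properties (S1) and (S2) give
\begin{equation}\label{eq:estimate}
E(Z)\le\cost_G(P,Z)\le\beta^3E(Z).
\end{equation}
Assume $P\neq\emptyset$, as otherwise there is nothing to report.
\begin{itemize}
\item \emph{Furthest neighbor.} For every $c\in C_L$, store a point of $Q$ furthest from $c$ in $G_L$, and its distance. On a query $v$, return $E(\{v\})$ and the point $q$ stored for $\tau(v)$. By (S1), $\dist_G(v,q)\ge E(\{v\})$, so both answers are correct by~\eqref{eq:estimate}.
\item \emph{Radius and $k$-center.} Find a center set $Z^*\subseteq C_L$ minimizing $E$ by exhaustive search. Every center set $Z$ satisfies $E(Z^*)\le E(\tau(Z))=E(Z)$, so $\cost_G(P,Z^*)\le\beta^3\cost_G(P,Z)$. Searching over singletons gives the radius.
\item \emph{Diameter.} Query every $q\in Q$ and keep the largest answer. If $p$ is an end of a diametral pair of $P$, then (S2) for $Z=\{p\}$ gives $q\in Q$ such that the diameter is at most $\beta\,\dist_G(p,q)\le\beta\,\cost_G(P,\{q\})\le\beta^4E(\{q\})$.
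\end{itemize}
This proves Theorem~\ref{thm:general}.

\section{Maintaining a Sketch: Proof of Theorem~\ref{thm:sketch}}\label{sec:sketch}

Let $(G_0,P_0,C_0)$ be the initial instance and $(G,P,C)$ the current one. Put $\Lambda=\eta^{-1}\log_2D$. We compute a $\rho$-division of $G_0$, which is never changed. Every piece receives a fixed family of paths, given by the following lemma and constructed in Section~\ref{ss:shortcuts}.

\begin{lemma}\label{lem:shortcuts}
There are $\omega=\Oh(\log D)$ and $\ell_0=\Lambda^{\Oh(1)}$ such that, for every piece $H$, one can compute in polynomial time a family of paths of $H$, called \emph{shortcuts}, with the following properties.
\begin{itemize}
\item[(X1)] Every edge is a shortcut, and every vertex is internal to at most $\omega$ shortcuts.
\item[(X2)] If a vertex is internal to two shortcuts, then one of them is a subpath of the other.
\item[(X3)] Any two vertices $u,v$ in one component of $H$ are joined by a concatenation of at most $\ell_0$ shortcuts of total length at most $(1+\eta/3)\dist_H(u,v)$.
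\end{itemize}
\end{lemma}

Let $F$ be the set of edges of $G_0$ that have been deleted so far. An edge that is inserted again stays in $F$, and its new copy counts as an inserted edge. A shortcut is \emph{broken} if it contains an edge of $F$. The set $T$ of \emph{terminals} consists of:
\begin{itemize}
\item the boundary vertices and the ends of broken shortcuts;
\item the inserted vertices and the ends of all edges inserted so far;
\item the vertices whose membership in $P$ or $C$ has ever changed.
\end{itemize}
The set $T$ only grows. Put $T_H=T\cap V(H)$. We will use two facts.
\begin{itemize}
\item[(T1)] A vertex outside $T$ lies in exactly one piece $H$. All its edges in $G$ belong to $H-F$, and its membership in $P$ and $C$ is the initial one.
\item[(T2)] $\sum_H\big(|T_H|+|F\cap E(H)|+1\big)=\Oh(\omega m)$.
\end{itemize}
The first is immediate. For the second, (X1) implies that an edge lies on at most $2\omega+1$ shortcuts. So an update creates $\Oh(\omega)$ terminals, each in at most one piece. Theorem~\ref{thm:division} bounds the initial value of the sum by $\Oh(m)$.

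Until Section~\ref{ss:assemble} we work in one piece $H$. Let $X$ be the fixed multigraph on $V(H)$ that has, for every shortcut, an edge of the same length between its ends. We identify this edge with the shortcut. A walk in $X$ is \emph{intact} if it uses no broken shortcut. Its \emph{length} is its total weight, and its vertices are those it visits in $X$.

\subsection{Shortcuts}\label{ss:shortcuts}

\begin{proof}[Proof of Lemma~\ref{lem:shortcuts}]
Let $\omega=\lfloor\log_2D\rfloor+1$ and $\gamma=\eta/(10\omega)$. We build graphs $H^0=H,H^1,\dots$ on decreasing vertex sets. Each edge of $H^j$ will represent a path of $H$ with the same ends and length. These paths will be internally disjoint, with no internal vertex in $V(H^j)$. In particular, $H^j$ is $D$-bounded.

Given $H^j$, compute a $\rho_0$-division of it. For every piece $J$ of this division, let $J'$ be given by Theorem~\ref{thm:dam} for $\partial J$ and $\gamma$. Let $U_J$ consist of $\partial J$ and the vertices of $J'$ of degree other than two. The vertex set of $H^{j+1}$ is $\bigcup_JU_J$. Every path in $J'$ that joins two distinct vertices of $U_J$ and has no internal vertex in $U_J$ becomes an edge. Among parallel edges we keep a shortest one. The internal vertices of these paths have degree two in $J'$ and lie in no other piece, so the invariant is preserved.

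We have $|V(H^{j+1})|\le|V(H^j)|\cdot\Lambda^{\Oh(1)}/\rho_0$. For a suitable $\rho_0=\Lambda^{\Oh(1)}$ this is at most $|V(H^j)|/2$, so $H^\omega$ is empty. The shortcuts are the paths represented by the edges of $H^0,\dots,H^{\omega-1}$.

A vertex is internal to at most one shortcut from each $H^j$, which gives (X1). For $j<j'$, a shortcut from $H^{j'}$ is a concatenation of shortcuts from $H^j$, which gives (X2).

For (X3), consider a shortest path in $H^j$. If it has no boundary vertex, then it lies in one piece and has $\Oh(\rho_0^3)$ edges. Otherwise, let $x$ and $y$ be its first and last boundary vertices. The parts before $x$ and after $y$ have $\Oh(\rho_0^3)$ edges. Splitting the middle part at its boundary vertices shows that $\dist_{H^{j+1}}(x,y)\le(1+\gamma)\dist_{H^j}(x,y)$, and we continue with $x$ and $y$ in $H^{j+1}$. In total we use $\Oh(\omega\rho_0^3)$ shortcuts and lose a factor $(1+\gamma)^\omega\le1+\eta/3$.
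\end{proof}

\subsubsection{Shortcuts survive deletions}

\begin{lemma}\label{lem:robust}
There is an integer $\ell=\Lambda^{\Oh(1)}$ such that the following holds at all times. Let $T_H\subseteq S\subseteq V(H)$, and let $a,b\in S$ be distinct vertices connected in $H-F$. Then $X$ has an intact walk from $a$ to $b$ of length at most $(1+\eta)\dist_{H-F}(a,b)$ that is a concatenation of walks, each with at most $\ell$ edges and both ends in $S$.
\end{lemma}
\begin{proof}
Write $d=\dist_{H-F}$. Let $\delta=\eta/(30\log_2D)$ and $g(s)=1+10\delta\log_2s$, so that $1\le g(s)\le1+\eta/3$ for $1\le s\le D$. By induction on the integer $s=d(a,b)$, we find a concatenation of the required form with length at most $(1+\eta/3)\,s\,g(s)$. This suffices, as $(1+\eta/3)^2\le1+\eta$.

Let $\pi$ be a shortest path from $a$ to $b$ in $H-F$. For $x$ on $\pi$, let $r(x)=\min\{d(a,x),d(x,b)\}$.

\medskip\noindent
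\emph{Case 1: $d(x,u)<\delta\,r(x)$ for some $x$ on $\pi$ and some $u\in S$.}
Put $r=r(x)$, and assume by symmetry that $r=d(a,x)\le s/2$. Since $d(x,u)<r$, we have $u\notin\{a,b\}$. Moreover,
\[ s_1:=d(a,u)\le(1+\delta)r\le\tfrac34s,\qquad s_2:=d(u,b)\le s-r+\delta r<s. \]
Concatenate the walks that the induction gives for $(a,u)$ and $(u,b)$. As $10\log_2(4/3)>4$, we have $g(s_1)\le g(s)-4\delta$. Using $g(s)\le2$, we obtain
\begin{align*}
s_1g(s_1)+s_2g(s_2)&\le(1+\delta)r\,(g(s)-4\delta)+(s-r+\delta r)\,g(s)\\
&=s\,g(s)+2\delta r\,g(s)-4\delta(1+\delta)r\le s\,g(s).
\end{align*}

\noindent
\emph{Case 2: $d(x,S)\ge\delta\,r(x)$ for all $x$ on $\pi$.}
We move along $\pi$ in rounds, starting from $a$. In a round that starts at $x\neq b$, let $y$ be the last vertex of $\pi$ with $d(x,y)\le\delta\,r(x)/2$.

If $y\ne x$, go from $x$ to $y$ by the walk from (X3). Its length is at most $(1+\eta/3)d(x,y)<\delta\,r(x)$. This walk is intact. Otherwise, expanding it in $H$ and stopping before its first edge from $F$ would give a walk in $H-F$ from $x$ to $S$ of length less than $\delta\,r(x)$. Then, if $y\ne b$, take the next edge of $\pi$, which is an unbroken shortcut.

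The resulting walk has length at most $(1+\eta/3)s$. Every round except the last advances by more than $\delta\,r(x)/2$. So it either multiplies the distance from $a$ by at least $1+\delta/2$, or multiplies the distance to $b$ by at most $1-\delta/2$. Both distances are monotone along $\pi$ and lie in $[1,D]$ at its internal vertices. Hence there are $\Oh(\delta^{-1}\log D)$ rounds, and the whole walk has at most $\ell=\Oh(\ell_0\,\delta^{-1}\log D)$ edges.
\end{proof}

\subsubsection{Shallow minors of the shortcut graph}

\begin{lemma}\label{lem:sparse}
There is a positive integer $\nabla=\Oh(\omega\ell)$ with the following property. Let $B_1,\dots,B_N\subseteq V(X)$ be disjoint sets with centers $b_i\in B_i$. Suppose that every vertex of $B_i$ is joined to $b_i$ by a path in $X[B_i]$ with at most $2\ell$ edges. Then at most $\nabla N$ pairs of these sets are adjacent in $X$.
\end{lemma}
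\begin{proof}
Let $M$ be the number of adjacent pairs. For each such pair $e=\{i,j\}$, choose a path $\pi_e$ in $X[B_i\cup B_j]$ from $b_i$ to $b_j$ with at most $4\ell+2$ vertices. Let $\widehat\pi_e$ be the connected subgraph of $H$ formed by its shortcuts. An index $i'\notin e$ \emph{blocks} $e$ if some vertex of $\pi_e$ is internal to a shortcut with an end in $B_{i'}$. By (X1), at most $s=2\omega(4\ell+2)$ indices block $e$.

Suppose that $e\cap e'=\emptyset$ and that $\widehat\pi_e$ meets $\widehat\pi_{e'}$. By (X2), whenever two shortcuts meet, an end of one lies on the other. The paths $\pi_e$ and $\pi_{e'}$ are disjoint in $X$, so a vertex of one of them is internal to a shortcut of the other. Thus an index of one pair blocks the other pair.

Sample every index independently with probability $p=1/(2s)$. Let $J$ be the graph on the sampled indices whose edges are the adjacent pairs that no sampled index blocks. Each adjacent pair is an edge of $J$ with probability at least $p^2(1-sp)=p^2/2$. By the previous paragraph, disjoint edges $e,e'$ of $J$ have disjoint subgraphs $\widehat\pi_e,\widehat\pi_{e'}$.

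We claim that $J$ has no $K_{h^2}$ minor. Suppose it does, and index the branch sets by pairs $(a,b)\in[h]^2$. Let $J_a$ be the connected subgraph induced by the branch sets $(a,1),\dots,(a,h)$. For $a<b$, let $e_{ab}$ be an edge between the branch sets $(a,b)$ and $(b,a)$. These edges form a matching.

The subgraphs $\widehat J_a=\bigcup_{e\in E(J_a)}\widehat\pi_e$ of $H$ are connected and pairwise disjoint. The subgraphs $\widehat\pi_{e_{ab}}$ are also pairwise disjoint. Each $\widehat\pi_{e_{ab}}$ meets $\widehat J_a$ and $\widehat J_b$, and avoids all other $\widehat J_c$. This gives a $K_h$ minor in $H$, a contradiction.

Hence $|E(J)|=\Oh(|V(J)|)$ for every sample. Taking expectations gives $Mp^2/2=\Oh(pN)$, that is, $M=\Oh(sN)$.
\end{proof}

\subsection{Active sets}

Let $A\subseteq V(H)$ be a set of \emph{active} vertices. A walk in $X$ is \emph{free} if all its internal vertices are inactive. For $v\in V(H)$, let $\Link(v)$ be the set of active vertices other than $v$ that are joined to $v$ by a free walk with at most $2\ell$ edges. These notions do not depend on $F$.

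\begin{lemma}\label{lem:closure}
There is $\mu=\Lambda^{\Oh(1)}$ and an algorithm that receives \emph{requests} for vertices of $H$, one at a time, and spends polynomial time on each. It maintains a growing, linearly ordered set $A$ that contains all requested vertices. New vertices are appended to the order. After each request:
\begin{itemize}
\item[(A1)] $|A|$ is at most $\mu$ times the number of requested vertices;
\item[(A2)] $|\Link(v)|\le\mu$ for every inactive $v$;
\item[(A3)] at most $\mu$ vertices of $\Link(a)$ precede $a$, for every active $a$.
\end{itemize}
\end{lemma}
\begin{proof}
We keep $A$ partitioned into \emph{clusters}. Put $\xi=2\nabla$. A requested inactive vertex becomes a singleton cluster. Then, while $\Link(v)$ meets at least $\xi$ clusters for some inactive $v$, we choose free walks with at most $2\ell$ edges from $v$ to $\xi$ different clusters. We activate the inactive vertices of these walks as one new cluster. It has at most $2\ell\xi$ vertices and is adjacent to at least $\xi$ older clusters.

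Suppose that $t$ clusters were created by requests and $j$ by the loop. Lemma~\ref{lem:sparse} applies to the clusters and gives $j\xi\le\nabla(t+j)$. So $j\le t$ and $|A|\le(1+2\ell\xi)t$. When the loop stops, every inactive $v$ satisfies $|\Link(v)|\le\lambda:=2\ell\xi^2$.

It remains to order the set $B$ of vertices activated during the current request. A vertex $a\in B$ was inactive before the request, and a walk that is free now was free then. So $\Link(a)$ contains at most $\lambda$ vertices outside $B$.

Call $a,a'\in B$ \emph{linked} if $a'\in\Link(a)$. Consider any $B'\subseteq B$, and choose a free path with at most $2\ell$ edges for each linked pair in $B'$. An inactive vertex $v$ lies on at most $\lambda^2$ of these paths, since their ends belong to $\Link(v)$. So we can greedily select a $1/(2\ell\lambda^2)$ fraction of the paths that are internally disjoint. Assign the interior of each selected path to one of its ends, and apply Lemma~\ref{lem:sparse} with the vertices of $B'$ as centers. It follows that $B'$ contains at most $2\ell\lambda^2\nabla|B'|$ linked pairs.

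Hence every nonempty $B'\subseteq B$ has a vertex linked to at most $4\ell\lambda^2\nabla$ others in $B'$. Order $B$ by repeatedly removing such a vertex and placing it last among those that remained. Then (A3) holds on $B$ with the bound $\lambda+4\ell\lambda^2\nabla$. It continues to hold later, because the set of predecessors of $a$ is fixed and no new free walks appear.
\end{proof}

\subsection{Representatives}\label{ss:reps}

Fix a set $Y\subseteq V(H)$, and let $A$ be maintained by Lemma~\ref{lem:closure}. For an inactive vertex $v$, let $\cW(v)$ be the set of free walks that start at $v$ and have at most $\ell$ edges, including the trivial walk. The \emph{gates} of $v$ are the active vertices at which these walks end. The \emph{key} of $v$ is its last gate in the order of $A$, or $\bot$ if it has no gate.

For $z\in A\cup\{\bot\}$, we define the following.
\begin{itemize}
\item The \emph{group} $Y_z$ is the set of inactive vertices of $Y$ with key $z$.
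\item The \emph{territory} $H_z$ is the subgraph of $H$ formed by $Y_z$ and all shortcuts used by walks in $\cW(v)$, for $v\in Y_z$.
\item The set $\Gamma_z\subseteq V(H_z)$ consists of all gates of vertices of $Y_z$.
\item Two vertices of $Y_z$ are in the same \emph{class} if they have the same value of $\lceil\log_{1+\eta}\dist_{H_z}(\cdot,a)\rceil$, possibly $\infty$, for every $a\in\Gamma_z$.
\end{itemize}
All these objects can be computed by breadth-first search and shortest path computations.

For every class, Lemma~\ref{lem:static} gives an $\eta$-coreset for that class in the graph $H_z$. Its points are the \emph{representatives} of the class. After each request, we recompute the representatives of a group only if $Y_z$, $H_z$, or $\Gamma_z$ has changed. Let $R$ consist of $A$ and all vertices that have ever been representatives.

\begin{lemma}\label{lem:few}
At all times, $|R|\le(|A|+1)\cdot f(\eta)^2\Lambda^{\Oh(1)}$.
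\end{lemma}
\begin{proof}
First consider one group. If $a\ne z$ is a gate of $v\in Y_z$, then $a$ precedes $z$, and joining two walks of $\cW(v)$ at $v$ shows that $a\in\Link(z)$. By (A3), $|\Gamma_z|\le\mu+1$. Also $\Gamma_\bot=\emptyset$. The class of $v$ is determined by the set
\[ \{(a,i):a\in\Gamma_z,\ 0\le i\le\lceil\log_{1+\eta}D\rceil,\ \dist_{H_z}(v,a)\le(1+\eta)^i\}, \]
which lies in a universe of size $\Oh(\mu\Lambda)$. By Theorem~\ref{thm:vc} for $H_z$ and the Sauer--Shelah lemma, there are $\Lambda^{\Oh(1)}$ classes. So one computation for a group selects at most $f(\eta)^2\Lambda^{\Oh(1)}$ representatives.

Next we count the computations. Initially there is only the group $Y_\bot$. Suppose that a request activates a set $B\neq\emptyset$. Below, $\cW$ and $\Link$ refer to the state before the request. Call an inactive vertex $v$ \emph{affected} if a walk of $\cW(v)$ visits some $y\in B$. An unaffected vertex keeps its walks, its gates, and its key.

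Let $v$ be affected through $y$. If its old key $z$ is not $\bot$, then the walk from $y$ through $v$ to $z$ shows that $z\in\Link(y)$. If $v$ stays inactive, then cutting the walk to $y$ at its first vertex in $B$ gives a new gate in $B$. As $B$ is appended to the order, the new key of $v$ lies in $B$.

Thus only the groups with keys in $\{\bot\}\cup B\cup\bigcup_{y\in B}\Link(y)$ are recomputed. By (A2) there are at most $(\mu+2)|B|$ of them. Altogether there are at most $1+(\mu+2)|A|$ computations.
\end{proof}

The representatives were chosen by looking only at $H$. We now show that they are valid in the current graph $G$.

\begin{lemma}\label{lem:twins}
Suppose that $T_H\subseteq A$. Then every territory is a subgraph of $G$. Moreover, if $u,v\in Y_z$ are in the same class and $x\in V(G)$, then at least one of the following holds:
\begin{itemize}
\item[(a)] $\dist_G(u,x)\le(1+\eta)^2\dist_G(v,x)$;
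\item[(b)] $x$ is an inactive vertex of $H_z$, and $\dist_{H_z}(v,x)\le(1+\eta)\dist_G(v,x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Every shortcut on a free walk from an inactive vertex has an inactive end, whereas both ends of a broken shortcut lie in $T_H$. Hence $H_z\subseteq H-F\subseteq G$.

If $\dist_G(v,x)=\infty$, then (a) holds. If $x=v$, then (b) holds. Otherwise, take a shortest path from $v$ to $x$ in $G$, and let $y$ be its first vertex in $T\cup\{x\}$. Then $y\ne v$, and by (T1) the part from $v$ to $y$ lies in $H-F$.

Apply Lemma~\ref{lem:robust} to $v$ and $y$, with $S=T_H\cup\{v,y\}$. In the resulting concatenation, take the last constituent walk that starts at $v$. It ends in $T_H\cup\{y\}$. Cut it at its first active vertex, if there is one. We obtain a walk $w\in\cW(v)$ whose last vertex $a$ is active or equal to $x$. The rest of the concatenation, followed by the rest of the shortest path, leads from $a$ to $x$ in $G$. Writing $|w|$ for the length of $w$, we get
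\[ |w|+\dist_G(a,x)\le(1+\eta)\dist_G(v,x). \]
Also $\dist_{H_z}(v,a)\le|w|$. If $a$ is inactive, then $a=x$ and (b) holds. If $a$ is active, then $a\in\Gamma_z$. Since $u$ and $v$ are in the same class,
\[ \dist_G(u,a)\le\dist_{H_z}(u,a)\le(1+\eta)\dist_{H_z}(v,a)\le(1+\eta)|w|. \]
Now (a) follows from the triangle inequality.
\end{proof}

The distance profiles give no information in case (b). This is where the coresets are used.

\begin{lemma}\label{lem:local}
Suppose that $T_H\subseteq A$. For every inactive $p\in Y$ and every center set $Z\subseteq V(G)$, some representative $q$ of the class of $p$ satisfies $\dist_G(p,Z)\le(1+\eta)^2\dist_G(q,Z)$.
\end{lemma}
\begin{proof}
Let $p\in Y_z$ and $Z'=Z\cap V(H_z)$. If $Z'=\emptyset$, let $q$ be any representative of the class. Otherwise, the coreset property gives a representative $q$ with $\dist_{H_z}(p,Z')\le(1+\eta)\dist_{H_z}(q,Z')$.

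Let $x\in Z$ be closest to $q$ in $G$, and apply Lemma~\ref{lem:twins} with $u=p$ and $v=q$. In case (a) we are done. In case (b) we have $x\in Z'$, and
\[ \dist_G(p,Z)\le\dist_{H_z}(p,Z')\le(1+\eta)\dist_{H_z}(q,x)\le(1+\eta)^2\dist_G(q,x).\qedhere \]
\end{proof}

\subsection{Sparsifying a piece}

\begin{lemma}\label{lem:sparsifier}
Let $A$ be maintained by Lemma~\ref{lem:closure}, with $T_H\subseteq A$ initially and after every update. One can maintain, in polynomial time per update, a weighted multigraph $M_H$ on a growing vertex set $U$, where $A\subseteq U\subseteq V(H)$, such that:
\begin{enumerate}
\item the edges of $M_H$ represent internally disjoint paths of $H-F$ with the same ends and lengths, and with no internal vertex in $U$;
\item $\dist_{M_H}(a,b)\le(1+\eta)\dist_{H-F}(a,b)$ for all $a,b\in A$;
\item the initial size of $M_H$ plus the total number of changes to it is at most $(|A|+|F\cap E(H)|)\cdot\Lambda^{\Oh(1)}$.
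\end{enumerate}
\end{lemma}
\begin{proof}
Consider two distinct active vertices joined by an intact free walk with at most $\ell$ edges. We store a shortest such walk as the \emph{route} of the pair. The set of eligible walks for a pair only shrinks. So we replace a route only when, at the end of an update, it is no longer intact and free. A shortcut is \emph{selected} if it has ever been used by a route.

Let $U$ consist of $A$ and the ends of the selected shortcuts. Cut every selected shortcut, viewed as a path of $H$, at the vertices of $U$, and call the resulting paths \emph{segments}. The multigraph $M_H$ has one edge for each distinct segment that avoids $F$.

If two segments share an internal vertex, then by (X2) one of their shortcuts contains the other. The ends of both shortcuts are in $U$, so the two segments coincide. This proves item 1.

For item 2, apply Lemma~\ref{lem:robust} with $S=A$, and cut the walk at all its active vertices. Each part is intact and free, and has at most $\ell$ edges. Discard the closed parts, and replace every other part by the route between its ends. Every route is a concatenation of segments that avoid $F$.

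For item 3, we first count routes. Suppose that a pair $a,a'$ ever has a route, where $a'$ precedes $a$. Then $a'\in\Link(a)$ right after the request that activated $a$. By (A3), there are at most $\mu|A|$ such pairs. A route can be abandoned for two reasons.
\begin{itemize}
\item It stops being free. Charge it to an internal vertex $y$ activated by the first request that made it non-free. Just before that request, both its ends were in $\Link(y)$. By (A2), $y$ is charged at most $\mu^2$ times.
\item It is still free but has a broken shortcut. Both ends of that shortcut are active, so it is the whole route. This happens at most once per broken shortcut.
\end{itemize}
So at most $(\mu+\mu^2)|A|+(2\omega+1)|F\cap E(H)|$ routes are ever chosen. The number $\sigma$ of selected shortcuts is at most $\ell$ times this, and $|U|\le|A|+2\sigma$.

A selected shortcut that now has $j$ internal vertices in $U$ has contributed at most $2j+1$ segments over time. By (X1), at most $\sigma+2\omega|U|$ segments have ever existed. Since $U$ and $F$ only grow, each of them enters and leaves $M_H$ at most once.
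\end{proof}

\subsection{Assembling the sketch}\label{ss:assemble}

In every piece $H$ we run three copies of the algorithm of Lemma~\ref{lem:closure}.
\begin{enumerate}
\item The first receives the vertices of $T_H$ as requests and maintains $A^1_H$. Section~\ref{ss:reps}, applied to it with $Y=P_0\cap V(H)$, gives a set $R^1_H$.
\item The second receives the vertices of $R^1_H$ and maintains $A^2_H$. Section~\ref{ss:reps}, applied to it with $Y=C_0\cap V(H)$, gives a set $R^2_H$.
\item The third receives the vertices of $R^2_H$ and maintains $A^3_H$. Lemma~\ref{lem:sparsifier}, applied to it, gives $M_H$.
\end{enumerate}
No copy sends requests to an earlier one. Initially and after every update,
\[ T_H\subseteq A^1_H\subseteq R^1_H\subseteq A^2_H\subseteq R^2_H\subseteq A^3_H. \]
Let $G'$ be the union of $T$, all multigraphs $M_H$, and the inserted edges currently present in $G$. Among parallel edges we keep only a shortest one. Put
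\[ P'=P\cap\Big(T\cup\bigcup_HR^1_H\Big),\qquad C'=C\cap\Big(T\cup\bigcup_HR^2_H\Big). \]
For $c\in C'$, let $\tau(c)=c$. By (T1), a vertex $c\in C\setminus C'$ lies in a unique piece $H$ and belongs to $C_0\setminus A^2_H$. Let $\tau(c)$ be any representative of its class in the second copy. This representative is inactive in that copy, so it is not a terminal and still belongs to $C$. Hence $\tau(c)\in C'$. In the same way, all current representatives in the first copy belong to $P'$.

\paragraph{Distances.}
By item 1 of Lemma~\ref{lem:sparsifier} and (T1), the edges of $G'$ represent internally disjoint paths of $G$ with the same lengths, whose internal vertices avoid $V(G')$. So $G'$ is a minor of $G$, it is $D$-bounded, and $\dist_{G'}\ge\dist_G$.

Let $V^*=T\cup\bigcup_HA^3_H$. This set contains $P'\cup C'$, and $V^*\cap V(H)=A^3_H$ because boundary vertices are terminals. Cut a shortest path of $G$ between two vertices of $V^*$ at all its vertices in $V^*$. By (T1), each part is an inserted edge, or a path in some $H-F$ with both ends in $A^3_H$. Item 2 of Lemma~\ref{lem:sparsifier} now gives
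\begin{equation}\label{eq:dist}
\dist_G(x,y)\le\dist_{G'}(x,y)\le(1+\eta)\dist_G(x,y)\qquad\text{for all }x,y\in V^*.
\end{equation}

\paragraph{Property (S1).}
Let $c\in C$ and $q\in P'$. If $c\in C'$, use~\eqref{eq:dist}. Otherwise, let $H$ be the piece of $c$. If $q\in V(H)$, then $q\in R^1_H$, so $q$ is active in the second copy. Hence case (b) of Lemma~\ref{lem:twins} cannot occur in that copy for $x=q$. Applying the lemma to $c$ and $\tau(c)$ in both orders gives $\dist_G(c,q)\approx_{(1+\eta)^2}\dist_G(\tau(c),q)$. Together with~\eqref{eq:dist}, this proves (S1) with $\alpha=(1+\eta)^3$.

\paragraph{Property (S2).}
A point $p\in P\setminus P'$ lies in some piece $H$ and belongs to $P_0\setminus A^1_H$. For every center set $Z$, Lemma~\ref{lem:local} for the first copy gives $q\in P'$ with $\dist_G(p,Z)\le(1+\eta)^2\dist_G(q,Z)$.

\paragraph{Size and number of updates.}
By (A1) and Lemma~\ref{lem:few},
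\[ |A^3_H|\le(|T_H|+1)\cdot f(\eta)^4\Lambda^{\Oh(1)}. \]
By (T2) and item 3 of Lemma~\ref{lem:sparsifier}, the initial sizes of the multigraphs $M_H$ and all changes to them sum to at most $m\,f(\eta)^4\Lambda^{\Oh(1)}$. The input updates add at most $m$ further vertex or edge changes. Each change causes at most two changes in the simple graph $G'$. A vertex enters or leaves $P'$ only when it first joins $T\cup\bigcup_HR^1_H$ or when an input update changes its membership, and similarly for $C'$. Thus the sketch has at most $\kappa m$ vertices and undergoes at most $\kappa m$ updates, for $\kappa=f(\eta)^4\Lambda^{\Oh(1)}$.

After each input update we output the net changes in this order: edge deletions, vertex insertions, edge insertions, and membership changes. A change of weight counts as a deletion and an insertion. Every intermediate graph is then a subgraph of the old or the new $G'$, so it is $D$-bounded.

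\paragraph{Running time.}
The division takes time $\Oh(m\rho\log D)$ and has $\Oh(m)$ pieces. Initializing a piece, or processing an update in it, takes time polynomial in $\rho$ and $\Lambda$. This includes recomputing $\tau$ on the whole piece. A new terminal is not a boundary vertex, so an update changes $T_H$ or $F\cap E(H)$ in at most two pieces $H$. The other pieces need no work. Parallel edges are kept in balanced search trees. The total time is $m(\rho\kappa)^{\Oh(1)}$, which proves Theorem~\ref{thm:sketch}.

\end{document}
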